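\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\def\Ig{\mathrm{Ig}}\def\Gr{\mathrm{Gr}}\def\B{\mathrm{B}}\def\Hone{\mathrm{H}^1}
\def\der{\mathrm{der}}\def\perf{\mathrm{perf}}
\def\AA{\mathbb{A}}\def\FF{\mathbb{F}}\def\GG{\mathbb{G}}\def\JJ{\mathbb{J}}
\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}
\def\Cs{\mathscr{C}}\def\Gs{\mathscr{G}}
\def\Ac{\mathcal{A}}\def\Mc{\mathcal{M}}\def\Nc{\mathcal{N}}\def\Oc{\mathcal{O}}
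\def\Pc{\mathcal{P}}\def\Rc{\mathcal{R}}\def\Wc{\mathcal{W}}
\def\bsf{\mathsf{b}}\def\bbf{\mathbf{b}}\def\uf{\mathfrak{u}}
\newcommand{\rpot}[1]{(\!(#1)\!)}
\newcommand{\pot}[1]{[\![#1]\!]}

\title{On Hecke orbits of $G$-shtukas over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Oort's Hecke orbit conjecture for moduli spaces of global $G$-shtukas. For every reductive group $G$, apart from one exception in characteristic $2$, the closure of a Hecke orbit is a union of connected components of its central leaf. If $G$ is simply connected and absolutely almost simple, the non-basic Igusa varieties are irreducible. As a consequence, the Zariski closure of an isogeny class depends only on its Kottwitz point and its localisations.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $C$ is a smooth projective geometrically connected curve over a finite field $\FF_q$ of characteristic $p$, with function field $F$, and $G$ is a connected reductive $F$-group. We write $k$ for an algebraic closure of $\FF_q$ and $\sigma$ for the Frobenius of $\breve F=F\otimes_{\FF_q}k$. The isogeny class of a global shtuka over $k$ is recorded by its generic fibre, a $G$-isoshtuka, and thus by an element of the set $\B(F,G)$ of $\sigma$-conjugacy classes in $G(\breve F)$. Hamacher and Kim \cite{HK1} classified these elements by a Kottwitz point $\bar\kappa_G$ and a Newton point $\bar\nu_G$. This paper is about the position of the isogeny classes inside the moduli space of shtukas, that is, about their Zariski closures.

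Fix a non-empty finite set $S$ of places, a leg $\bar x\in C(k)$ above each $x\in S$, and a family $b=(b_x)_{x\in S}$ with $b_x\in G(\breve F_x)$. The shtukas whose localisation at every $x\in S$ lies in the isogeny class of $b_x$ form a \emph{Newton stratum}. It is a union of \emph{central leaves} $\Cs$, along which the localisations are constant up to isomorphism. All these leaves are covered by one perfect scheme, the \emph{Igusa variety} $\Ig^b$. Let $J_x$ be the $\sigma$-centraliser of $b_x$. The group $\JJ=G(\AA^S)\times\prod_{x\in S}J_x(F_x)$ acts on $\Ig^b$, and by \cite[Thm.~1.4]{HK2}
\[
 \Ig^b(k)=\bigsqcup_{[\bsf]}J_\bsf(F)\backslash\JJ ,
\]
where $[\bsf]$ runs over the classes in $\B(F,G)$ which localise to $[b_x]$ at $x\in S$ and to $[1]$ elsewhere, and $J_\bsf$ is the automorphism group of $\bsf$. So the isogeny classes are the orbits of $\JJ$. The orbits of $G(\AA^S)$, and their images in $\Cs$, are called \emph{Hecke orbits}.

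Our first result needs the following hypothesis.
\begin{equation}\tag{$*$}\label{star}
 \text{No root of $G_{\bar F}$ is divisible by $p$ in the character lattice.}
\end{equation}
It fails only if $p=2$ and $G_{\bar F}$ has a direct factor $\mathrm{Sp}_{2n}$ with $n\geq1$.

\begin{thm}\label{thm-cont}
 Assume \eqref{star}. Every closed Hecke-stable subset of a central leaf $\Cs$, or of $\Ig^b$, is a union of connected components.
\end{thm}

There is no condition on the ramification of $G$, the level at the legs, the number of legs or the bounds. It remains to understand the connected components. We call $b$ \emph{non-basic} if some $b_x$ is not basic. The next result holds in every characteristic.

\begin{thm}\label{thm-irred}
 Let $G$ be simply connected and absolutely almost simple, and let $b$ be non-basic. If $\Ig^b$ is non-empty, then it is irreducible, and so is every central leaf in the Newton stratum.
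\end{thm}

The classification of $\B(F,G)$ allows us to combine the two theorems.

\begin{thm}\label{thm-main}
 Assume \eqref{star}.
 \begin{enumerate}
  \item Two isogeny classes in $\Ig^b$ with the same Kottwitz point have the same Zariski closure. If the Galois action on $\pi_1(G)$ is trivial, then every isogeny class is Zariski dense in its Newton stratum.
  \item If $G^\der$ is simply connected and $G/G^\der$ is split, then every Hecke orbit is Zariski dense in $\Ig^b$, and hence in its central leaf.
 \end{enumerate}
\end{thm}

For instance, both density statements hold in every characteristic for $\mathrm{GL}_r$ and its inner forms, and for odd $p$ they hold for all simply connected groups. Some condition on the abelian part of $G$ is needed in (2), because weak approximation can fail for tori.

The two density statements are the analogues of Oort's conjectures for the moduli space of abelian varieties \cite[\S~6]{Oort}. There the ordinary case is due to Chai \cite{Chai1} and the general case to Chai and Oort (see \cite{CO} and the account in \cite{DvH}). For Shimura varieties of Hodge type at odd primes of good reduction, the analogue of Theorem~\ref{thm-cont} was proved by D'Addezio and van Hoften \cite{DvH}. The components of their Igusa varieties were determined by Kret and Shin \cite{KS} and by van Hoften and Xiao \cite{vHX}. For shtukas, leaves and Igusa varieties were constructed in \cite{HV,Neupert,HK2}, and the monodromy on the special fibre of a Drinfeld modular variety was determined in \cite{BB}. We know of no earlier general density theorem in this setting. Compared with Shimura varieties of Hodge type, one has to deal with all Dynkin types and non-minuscule bounds, with leaves that are not quasi-compact, and with monodromy groups over local fields of characteristic $p$, where there is no exponential map.

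The proof of Theorem~\ref{thm-cont} follows the plan of Chai--Oort and \cite{DvH}, which plays large monodromy against local rigidity. In section~\ref{sect-generic} we show that the generic isoshtuka of a Hecke-stable subvariety has no unexpected subobjects. A version of Margulis' non-divergence theorem \cite{Margulis} takes the place of quasi-compactness. In section~\ref{sect-mono} we pass from global to local subobjects. The result is an analogue of D'Addezio's parabolicity theorem \cite{DAddezio}. As in \cite{deJong} one studies vectors of maximal slope, and the new point is that their coefficients have bounded height. Section~\ref{sect-rigid} contains the rigidity argument. It uses Serre--Tate coordinates modelled on \cite{CS,Kim} and adapts Chai's method \cite{Chai2} to a non-commutative group by working in the affine Grassmannian. The corresponding rigidity theorem for $p$-divisible groups is due to Chai and Oort (see \cite{DvH}).

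Theorem~\ref{thm-irred} is proved in section~\ref{sect-irred} by counting points. The idea of reading off $\pi_0$ from the leading term of a trace formula is that of \cite{KS}. We only need an upper bound, and this lets us use positivity instead of the stable trace formula. Theorem~\ref{thm-main} is deduced in section~\ref{sect-closure}. We do not treat the finer question of orbits under the Hecke operators at a single place.

\subsection*{Notation and conventions}
For every place $w$ we fix a point $\bar w\in C(k)$ above it and a uniformiser $z=z_w$ of $O_w\subset F_w$. Thus $\breve F_w=k\rpot z$, with Frobenius $\sigma_w=\sigma^{\deg w}$, and we put $q_w=q^{\deg w}$. The letter $x$ denotes a place in $S$ and $v$ a place outside $S$. We set $b_v=1$ and $J_v=G_{F_v}$. The Newton cocharacter of $b_w$ is $\nu_w$, and $d=\sum_x\langle2\rho,\nu_x\rangle$, computed with dominant representatives. Local rings and residue fields of a Deligne--Mumford stack are those of an \'etale chart.

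\section{Preliminaries}

\subsection{}\label{ss-leaves}
Let $\Gs$ be a smooth affine model of $G$ over $C$ with connected fibres. A shtuka over a $k$-scheme $Y$ is a $\Gs$-torsor $\mathscr V$ on $C\times Y$ with an isomorphism $\phi\colon\sigma^*\mathscr V\to\mathscr V$ away from the legs. Its localisation at $w$ is its completion along $\bar w$, equipped with $\phi^{\deg w}$. Let $\Gr_w=LG/L^+\Gs$ be the affine Grassmannian at $w$. It is ind-of finite type, and we refer to its points as lattices. Every local shtuka over $k$ in the isogeny class of $b_x$ has the form $(e_x,b_x\sigma_x)$ with $e_x\in\Gr_x(k)$. We fix $e=(e_x)_{x\in S}$, let $e_v$ be the standard lattice, and denote by $\Cs$ the leaf defined by these local shtukas.

By \cite[Thm.~1.4]{HK2}, $\Cs$ is a smooth Deligne--Mumford stack, locally of finite type over $k$ and locally closed in the moduli stack of shtukas. The scheme $\Ig=\Ig^b$ trivialises the localisations at all places over $\Cs^\perf$, and is a pro-\'etale torsor under a compact open subgroup of $\JJ$. For any smaller compact open subgroup $K$, the stack $\Ig/K$ is therefore the perfection of a smooth stack. In particular the connected components of $\Ig$ are irreducible. Level structures outside $S$ are \'etale, so the Hecke correspondences exist on $\Cs$ itself and are finite \'etale.

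\subsection{}\label{ss-triples}
Let $R$ be a perfect $k$-algebra. By Beauville--Laszlo gluing, $\Ig(R)$ is the set of isomorphism classes of triples $(\Pc,\phi,h)$ of the following kind. The pair $(\Pc,\phi)$ is a $G$-isoshtuka over $F\otimes R$, and $h=(h_w)$ is a family of isomorphisms from $(G,b_w\sigma_w)$ to the localisations of $(\Pc,\phi)$ over $R\rpot{z_w}$, almost all of them integral for some spreading out of $\Pc$. To recover the shtuka, one uses the lattice $h_we_w$ at $\bar w$ and its transports under $\phi$ at the other points above $w$. An element $g\in\JJ$ acts by $h\mapsto hg$.

\subsection{}\label{ss-decent}
After $\sigma$-conjugating $(b_x,e_x)$ we may assume that $b_x$ is decent (\cite[\S~4]{Ko1}, \cite[\S~4]{ARH1}). Let $n$ be sufficiently divisible; we enlarge it whenever convenient. Put $Q=q^n$, $\tau=\sigma^n$ and, if $\deg w$ divides $n$, $L_w=\FF_Q\rpot{z_w}$. Then $e$ is defined over $\FF_Q$, and $b_w$, the elements of $J_w(F_w)$ and the cocharacter $\lambda_w=\frac n{\deg w}\nu_w$ are defined over $L_w$. Moreover
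\[
 (b_w\sigma_w)^{n/\deg w}=a_w\tau,\qquad a_w=\lambda_w(z).
\]
The element $a=(a_x)_{x\in S}$ is central in $\JJ$. The moduli problem $\Ig$ and the action of $\JJ$ are defined over $\FF_Q$, and the isomorphism $\phi^n\colon\tau^*\Pc\to\Pc$ shows that
\begin{equation}\label{eq-frob}
 \tau^*\tilde y=\tilde y\cdot a\qquad\text{for }\tilde y\in\Ig(k).
\end{equation}
We denote by $U_w\subset G_{L_w}$ the unipotent subgroup whose roots are those which are negative on $\lambda_w$.

Every representation of $G$ extends to a representation of $\Gs$ on a vector bundle over $C$, and we tacitly choose such an extension. By \cite[Prop.~2.2]{ARH2} there is a faithful representation $\Gs\to\mathrm{SL}(W_0)$ with $\det W_0$ trivial and quasi-affine quotient. Let $r$ be its rank. A shtuka gives a vector bundle $\Wc_0$ of rank $r$ and degree $0$.

\begin{lem}\label{lem-qc}
 Consider a set of geometric points of $\Cs$ for which the degrees of the $\phi$-stable subbundles of $\Wc_0$ have a common upper bound. Then this set lies in a quasi-compact open substack of $\Cs$.
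\end{lem}
\begin{proof}
 The shtukas in $\Cs$ are uniformly bounded. So $\phi$ maps $\sigma^*\Wc_0$ into $\Wc_0(\Delta)$ for a fixed effective divisor $\Delta$, and the morphism from $\Cs$ to the stack of vector bundles is quasi-compact \cite[\S\S~2, 3]{ARH2}. A step of the Harder--Narasimhan filtration at which the slope drops by more than $\deg\Delta$ is $\phi$-stable. Let $\Nc$ be the first such step, or $\Nc=\Wc_0$ if there is none. Then $\mu_{\max}(\Wc_0)\leq\mu(\Nc)+r\deg\Delta$, so the bundles $\Wc_0$ form a bounded family.
\end{proof}

\section{The generic isoshtuka of a Hecke-stable substack}\label{sect-generic}

In this and the next two sections, $Z\subset\Cs$ is a reduced closed Hecke-stable substack and $\eta$ is one of its generic points. Let $\Omega$ be an algebraic closure of the residue field of $\eta$, and let $\tilde\eta=(\Pc,\phi,h)\in\Ig(\Omega)$ be any lift. A representation $W$ of $G$ over $F$ gives a vector space $\Wc=\Pc\times^GW$ over the function field of $C_\Omega$. We call a subspace of $\Wc$ \emph{periodic} if it is stable under some power of $\phi$.

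If $G$ is absolutely almost simple and $b$ is non-basic, we put $G'_w=G$ for all places $w$. Otherwise we let $G'_w$ be the normal subgroup of $G_{\breve F_w}$ generated by $U_w$.

\begin{prop}\label{prop-periodic}
 Let $\Nc\subset\Wc$ be periodic. For every place $w$, the subspace $h_w^{-1}(\Nc\otimes\Omega\rpot{z_w})$ of $W\otimes\Omega\rpot{z_w}$ is stable under $G'_w$.
\end{prop}

\subsection{}
For the proof we move $\tilde\eta$ by elements $g\in G(F_v)$. This does not change the isoshtuka. So a $\phi$-stable subspace $\Nc\subset\Wc$ defines a subbundle of the vector bundle attached to $\tilde\eta g$, whose degree we denote by $\deg_g\Nc$. The subspace $h_v^{-1}(\Nc\otimes\Omega\rpot{z_v})$ is $\sigma_v$-stable and hence defined over $F_v$. Let $\omega_\Nc\in\bigwedge W\otimes F_v$ be a primitive generator of its determinant. The lattice of $\tilde\eta g$ at $\bar v$ is $h_vge_v$, and all points above $v$ contribute equally to the degree. Therefore
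\begin{equation}\label{eq-deg}
 \deg_g\Nc=\deg_1\Nc+\deg(v)\cdot\ord(g^{-1}\omega_\Nc).
\end{equation}

\begin{lem}\label{lem-nondiv}
 Assume that $G$ splits over $F_v$ and that $q_v$ is sufficiently large. Let $\mathsf n\colon\GG_a\to G_{F_v}$ be a root subgroup. Then there is an unbounded set of $s\in F_v$ for which the points $\tilde\eta\,\mathsf n(s)$ lie over a single quasi-compact open substack of $\Cs$.
\end{lem}
\begin{proof}
 Let $\Nc$ run over the $\phi$-stable subspaces of $\Wc_0$ and write $\deg_s=\deg_{\mathsf n(s)}$. The polynomials $s\mapsto\mathsf n(-s)\omega_\Nc$ have degree at most $j$, for some $j\geq1$ independent of $v$. We assume $q_v>(r+1)j+1$ and put $c=j\deg v$. For a ball $B\subset F_v$ let $d_B(\Nc)=\min_{s\in B}\deg_s\Nc$. By \eqref{eq-deg} this minimum is given by the Gauss valuation of the polynomial on $B$. Among the $q_v$ maximal proper subballs $B'$ of $B$,
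 \begin{enumerate}
  \item[(a)] all but at most $j$ satisfy $\deg_s\Nc=d_B(\Nc)$ for every $s\in B'$, and
  \item[(b)] all satisfy $d_{B'}(\Nc)\leq d_B(\Nc)+c$.
 \end{enumerate}
 By (a) there is an $s\in B$ at which the minima for $\Nc\cap\Nc'$ and $\Nc+\Nc'$ are both attained. The usual inequality for degrees of subbundles thus gives
 \[
  d_B(\Nc\cap\Nc')+d_B(\Nc+\Nc')\geq d_B(\Nc)+d_B(\Nc').
 \]
 For $\Nc$ of rank $i$ put $\delta_B(\Nc)=d_B(\Nc)-c\,i(r-i)$, and let $\alpha(B)=\max_\Nc\delta_B(\Nc)$. Call $\Nc$ critical if $\delta_B(\Nc)>\alpha(B)-c$. If $\Nc\neq\Nc'$ have the same rank, then
 \[
  2\alpha(B)\geq\delta_B(\Nc\cap\Nc')+\delta_B(\Nc+\Nc')\geq\delta_B(\Nc)+\delta_B(\Nc')+2c,
 \]
 so they are not both critical. Hence there are at most $r+1$ critical subspaces. By (a) there is a subball $B'$ not containing $0$ with $\delta_{B'}(\Nc)=\delta_B(\Nc)$ for all critical $\Nc$. By (b) we get $\alpha(B')\leq\alpha(B)$.

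 Start with an arbitrarily large ball $B_0$ containing $0$ and iterate. The balls shrink to a point $s$ whose absolute value is the radius of $B_0$. As $\deg_s\Nc$ is locally constant in $s$, we have $\deg_s\Nc\leq\alpha(B_0)+cr^2$ for all $\Nc$. Finally $\alpha(B_0)\leq\max_\Nc\deg_{\mathsf n(0)}\Nc$, a bound independent of $B_0$. Now apply Lemma~\ref{lem-qc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-periodic}]
 Let $\Ac\subset\End(\Wc)$ be the algebra of endomorphisms which preserve all periodic subspaces. It is $\phi$-stable. Since the Hecke correspondences on $Z$ are finite \'etale, every $\tilde\eta g$ is a geometric generic point of $Z$. If $\tilde\eta g$ and $\tilde\eta g'$ lie over the same generic point, the two shtukas differ by an automorphism of $\Omega/k$. As $\Ac$ is intrinsic to the isoshtuka, this implies $\deg_g\Ac=\deg_{g'}\Ac$.

 Choose $v$ as in Lemma~\ref{lem-nondiv}. A quasi-compact open substack contains only finitely many generic points of $Z$. So by \eqref{eq-deg} the polynomial $\mathsf n(-s)\omega_\Ac$ is bounded on an unbounded set, and hence constant. This holds for every root subgroup. Therefore $\Ac$ is stable under conjugation by $\Aut(\Pc)^\der$.

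 Now transport everything to $W\otimes\Omega\rpot{z_x}$ by $h_x$. A periodic subspace becomes stable under a power of $a_x\tau$. It is the sum of its slope components, so it is stable under $\lambda_x$. Thus the subgroup of $G$ which maps into $\Ac$ contains the image of $\lambda_x$ and is normalised by $G^\der$. Every geometric point of $U_x$ is a commutator $[u,\lambda_x(z)]$ with $u\in U_x$. So this subgroup contains the normal subgroup generated by $U_x$. If $G$ is absolutely almost simple and some $U_x$ is non-trivial, we conclude that periodic subspaces are stable under $\Aut(\Pc)$, which gives the claim at all places.
\end{proof}

\section{Monodromy}\label{sect-mono}

\subsection{}\label{ss-hull}
Choose an \'etale morphism $Y\to Z$ through $\eta$, with $Y$ smooth, affine and connected. We may assume that $Y$ and the shtuka over it are defined over $\FF_Q$. Let $E$ be the function field of this model, so that $\Omega$ is an algebraic closure of $E$.

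Fix a place $w$ of degree dividing $n$. The ring $\Rc=L_w\otimes_{\FF_Q}E$ consists of those series in $E\rpot z$ which have only finitely many distinct coefficients. A representation $W$ of $G$ over $L_w$ gives a finite projective $\Rc$-module $\Mc=\Pc\times^GW$ with a $\tau$-linear operator $\phi^n$. The \emph{hull} of a vector $m\in\Mc\otimes\Omega\rpot z$ is the smallest subspace $\Nc\subset\Mc\otimes E\rpot z$ with $m\in\Nc\otimes\Omega\rpot z$.

\begin{prop}\label{prop-hull}
 Let $s$ be the largest weight of $\lambda_w$ on $W$, let $\omega\in W$ have weight $s$, and let $\Nc$ be the hull of $m=h_w\omega$. Then $h_w^{-1}(\Nc\otimes\Omega\rpot z)$ is stable under $G'_w$.
\end{prop}
\begin{proof}
 We first bound the coefficients of $m$. The operator $\psi=z^s\phi^{-n}$ on $\Mc\otimes\Omega\rpot z$ fixes $m$. Under $h_w$ it corresponds to $z^s\tau^{-1}a_w^{-1}$, which preserves a lattice because $s$ is maximal. Write $\Mc$ as a direct summand of $\Rc^N$ and extend $\psi$ by zero. Then $\psi(y)=\tau^{-1}(Py)$ for a matrix $P$ over $\Rc$, and
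 \[
  m=\psi^j(m)=P_j\,\tau^{-j}(m),\qquad P_j=\tau^{-1}(P)\,\tau^{-2}(P)\cdots\tau^{-j}(P).
 \]
 As $\psi$ preserves a lattice, the pole order of $P_j$ in $z$ is at most a constant $c$ independent of $j$. Let $|\cdot|$ be any non-archimedean absolute value on $\Omega$. Let $\beta$ be the maximum of $1$ and the absolute values of the finitely many coefficients occurring in $P$. The coefficients of $P_j$ have absolute value at most $\beta^{1/Q+\dots+1/Q^j}\leq\beta$. Writing $m=\sum m_iz^i$, we obtain
 \[
  |m_i|\leq\beta\max_{l\leq i+c}|m_l|^{1/Q^j}.
 \]
 Letting $j\to\infty$ gives $|m_i|\leq\beta$ for all $i$. So the coefficients of $m$ form a bounded set in the sense of Lemma~\ref{lem-functional}.

 Let $\ell\colon\Omega\to E$ be the functional given by that lemma, applied coefficientwise. For every $\alpha\in\Omega$ the vector $\ell(\alpha m)$ has finitely many distinct coefficients. So it lies in $\Nc_0=\Nc\cap\Mc$. If a linear form $\xi$ over $E\rpot z$ kills all these vectors, then $\ell(\alpha\langle\xi,m\rangle)=0$ for all $\alpha$, and hence $\langle\xi,m\rangle=0$. Therefore $\Nc_0$ spans $\Nc$. Moreover $\Nc$ is $\phi^n$-stable, by its minimality and because $\phi^nm=z^sm$. Thus $\phi^n\Nc_0\subset\Nc_0$.

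 Embed $W$ into $W'\otimes_FL_w$ for a representation $W'$ over $F$, and let $\Mc'=\Pc\times^GW'$ over $F\otimes E$. Then $\Mc\subset\Mc'\otimes_{F\FF_Q}L_w$. For a finite-dimensional $F\FF_Q$-subspace $\Lambda\subset L_w$, the $\phi^n$-module $\Mc'\otimes\Lambda$ is a direct sum of copies of $\Mc'$. So $\Nc_0\cap(\Mc'\otimes\Lambda)$ spans a periodic subspace of $(\Wc')^{\dim\Lambda}$. By Proposition~\ref{prop-periodic} its base change to $\Omega\rpot z$ is $G'_w$-stable. The same is then true for the image of this base change under the equivariant map to $\Wc'\otimes\Omega\rpot z$ given by a basis of $\Lambda$. As $\Lambda$ varies, these images span $\Nc\otimes\Omega\rpot z$.
\end{proof}

For places outside $S$ this argument is a form of the Tate and semisimplicity conjectures, which are known for $A$-motives (see \cite{Stalder}). We record the consequence that we need.

\begin{cor}\label{cor-dense}
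 Let $G$ be absolutely almost simple and $b$ non-basic. For every $v\notin S$, the image of $\Gal(E^s/Ek)$ in $G(F_v)$, defined by the action on $h_v$, is Zariski dense.
\end{cor}
\begin{proof}
 The Zariski closure of the image of $\Gal(E^s/E)$ is the stabiliser of the line through some vector $\omega$ in some representation. The line through $h_v\omega$ is Galois stable, so it descends to the hull of $h_v\omega$. Since $\lambda_v$ is trivial, Proposition~\ref{prop-hull} applies and shows that the closure is $G$. Now pass to commutators.
\end{proof}

\section{Formal neighbourhoods in central leaves}\label{sect-rigid}

\subsection{}\label{ss-coord}
A \emph{test ring} is the completed perfection $R=k\pot{t_1^{1/p^\infty},\dots,t_N^{1/p^\infty}}$ of a power series ring $R_0=k\pot{t_1,\dots,t_N}$. Its elements are the series with finitely many terms below each total degree. Let $I_A$ be the ideal of series all of whose terms have total degree at least $A$. For $x\in S$ we put $B(R)=\varprojlim_A(R/I_A)\rpot{z_x}$, and we define $B(R_0)$ in the same way. Note that $B(R_0)=k\rpot z\pot{t_1,\dots,t_N}$ is a domain.

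For an isocrystal $N$ over $\breve F_x$ with negative slopes, let $\tilde N(R)$ be the group of Frobenius invariants in $N\otimes B(R)$. If $N$ is simple of rank $r'$ and slope $-s/r'$, then in a suitable basis
\begin{equation}\label{eq-coord}
 \tilde N(R)=\Big\{(f,\sigma_xf,\dots,\sigma_x^{r'-1}f)\ \Big|\ f=\sum_{i\in\ZZ}f_iz^i,\quad f_{i-s}=f_i^{q_x^{r'}}\Big\}.
\end{equation}
Here $f_0,\dots,f_{s-1}$ are arbitrary elements of the maximal ideal. So $\tilde N$ is represented by a test ring in $s$ variables. Similarly we put
\[
 \tilde U_x(R)=\{u\in U_x(B(R))\mid b_x\sigma_x(u)b_x^{-1}=u\},\qquad\tilde U=\prod_{x\in S}\tilde U_x .
\]
Let $\uf_j\subset\Lie U_x\otimes\breve F_x$ be the subspace of $\lambda_x$-weight $-j$. The coordinate ring of $U_x$ over $\breve F_x$ is positively graded by $\lambda_x$, and its graded pieces are isocrystals. As isocrystals are semisimple, the square of the augmentation ideal has a Frobenius-stable graded complement in that ideal. This gives an isomorphism of varieties $(\xi_j)_j\colon U_x\to\bigoplus_j\uf_j$ which is equivariant for $b_x\sigma_x$ and $\lambda_x$. Hence $\tilde U_x\cong\prod_j\tilde\uf_j$, and $\tilde U$ is represented by a test ring in $d$ variables.

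The conditions $\xi_i=0$ for $i<j$ define a normal subgroup $U_{\geq j}$ of $U_x$, on which $\xi_j$ is the canonical homomorphism onto $\uf_j$. Two points have the same coordinates $\xi_1,\dots,\xi_j$ if and only if they agree modulo $U_{>j}$. On $\tilde U_x(R)$ we have $\tau(u)=a_x^{-1}ua_x$, so
\begin{equation}\label{eq-tau}
 \xi_j(\tau u)=z^j\,\xi_j(u).
\end{equation}

\subsection{}\label{ss-Gr}
Let $\Oc$ be the pro-Artinian ring of functions on the formal completion of $\Gr=\prod_{x\in S}\Gr_x$ at $e$. An element $u\in\tilde U(R)$ gives compatible points $ue\in\Gr(R/I_A)$ lifting $e$. So every $f\in\Oc$ has a value $f(u)\in R$. These points determine $u$. Indeed, an element of $\tilde U(R)$ which fixes $e$ has coordinates in $R\rpot z$, and \eqref{eq-coord} forces them to vanish because $R$ is reduced.

Fix $y\in Y(k)$ and a lift $\tilde y\in\Ig(k)$ of its image in $\Cs$. Over an Artinian local ring, a deformation of the shtuka $y$ is uniquely isomorphic to the constant deformation away from $S$. It is therefore the same as a deformation of the lattices $e_x$. This is the Serre--Tate theorem for shtukas \cite[\S~5]{ARH1}, and it identifies $\Oc$ with the deformation ring of $y$. We obtain surjections
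\[
 \Oc\longrightarrow D_0=\hat\Oc_{\Cs,y}\longrightarrow R_0=\hat\Oc_{Y,y}.
\]
For the rest of this section $D$ and $R$ are the completed perfections of $D_0$ and $R_0$.

\begin{prop}\label{prop-ST}
 There is an element $u\in\tilde U(D)$ such that the map $\Oc\to D$ is $f\mapsto f(u)$. The pair $(D,u)$ represents $\tilde U$. In particular $\Cs$ has dimension $d$.
\end{prop}
\begin{proof}
 Let $\Oc^{sh}$ be the strict henselisation of $\Cs$ at $y$. Over it we write the localisation at $x$ as $(e_x,\Phi\sigma_x)$ with $\Phi\in G(\Oc^{sh}\rpot z)$, using at the closed point the trivialisation given by $\tilde y$. Thus $\Phi$ reduces to $b_x$. The point $\tilde y$ extends to a point of $\Ig$ over $\Oc^{sh,\perf}$. This gives $h\in G(\Oc^{sh,\perf}\rpot z)$, reducing to $1$, with $he_x=e_x$ and $\Phi\sigma_x(h)=hb_x$. On the other hand the limit
 \[
  \Psi=\lim_{i\to\infty}(\Phi\sigma_x)^i(b_x\sigma_x)^{-i}\in G(B(D_0))
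 \]
 exists and satisfies $\Phi\sigma_x(\Psi)=\Psi b_x$. The map $\Oc\to D_0$ classifies the lattices $\Psi^{-1}e_x$. Put
 \begin{equation}\label{eq-u}
  u_x=\Psi^{-1}h\in G(B(D)).
 \end{equation}
 This element reduces to $1$, commutes with $b_x\sigma_x$, and satisfies $u_xe_x=\Psi^{-1}e_x$. Take a faithful representation with a weight basis over $L_x$. An entry $\sum f_iz^i$ of $u_x-1$ of weight $j$ satisfies $f_i=f_{i-j}^Q$. The $f_i$ lie in the maximal ideal and tend to $0$ for $i\to-\infty$, so the entry vanishes if $j\geq0$. Hence $u_x\in\tilde U_x(D)$.

 Let $R'$ be a test ring. A homomorphism $D\to R'$ is determined by the image of $u$, since $\Oc\to D_0$ is surjective. Conversely let $c\in\tilde U(R')$. The shtukas over $R'/I_A$ defined by $ce$ have localisations $(c_xe_x,b_x\sigma_x)$, and $c_x$ identifies these with $(e_x,b_x\sigma_x)$ compatibly in $A$. So the shtukas are uniformly bounded. As bounded moduli stacks are locally of finite type, they come from a shtuka over $R'$. Its localisations are constant, so it is a point of $\Cs$. We obtain a map $D\to R'$ taking $ue$ to $ce$, and hence $u$ to $c$.

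 Finally, the number of variables of a test ring is intrinsic, being the top degree of its local cohomology.
\end{proof}

Let $\mathfrak a$ be the kernel of $\Oc\to R_0$, and let $X\subset\tilde U$ be the subfunctor on which $\mathfrak a$ vanishes. It is represented by $R$. From now on $u=(u_x)$ denotes its universal point in $\tilde U(R)$. Our aim is to show that $X=\tilde U$.

Let $\bsf$ be the isoshtuka of $y$. By \cite[Prop.~6.2]{HK1}, $J_\bsf$ is a reductive $F$-group of the same absolute rank as $G$. Choose a maximal $F$-torus $T\subset J_\bsf$. By means of $\tilde y$, it is a maximal torus of every $J_w$. The next lemma is the local stabiliser principle of Chai and Oort.

\begin{lem}\label{lem-torus}
 For every finite set $\Sigma$ of places, the closure of $T(F)$ in $\prod_{w\in\Sigma}T(F_w)$ is open. The functor $X$ is stable under conjugation by an open subgroup of $\prod_{x\in S}T(F_x)$.
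\end{lem}
\begin{proof}
 There is a smooth surjection onto $T$ from an induced torus, and induced tori satisfy weak approximation. This proves the first claim. Let $\gamma\in T(F)$ fix $e$. It is a self-quasi-isogeny of $y$ which is an isomorphism at $S$. So the Hecke correspondence of its image in $G(\AA^S)$ has a branch fixing $y$. This branch does not change the localisations at $S$ of a deformation, but changes the identification of their special fibres by $\gamma^{\pm1}$. It therefore acts on $\Oc$ through the action of $\gamma^{\pm1}$ on $\Gr$. As $Z$ is Hecke-stable, $\mathfrak a$ vanishes at $\gamma ue=\gamma u\gamma^{-1}e$. Modulo $I_A$ the point $\gamma ue$ is a locally constant function of $\gamma$, so the second claim follows from the first.
\end{proof}

\begin{prop}\label{prop-generic}
 No non-zero regular function on $U_x$ over $\breve F_x$ vanishes at $u_x\in U_x(B(R))$.
\end{prop}
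\begin{proof}
 Let $P^+$ be the parabolic subgroup on which $\lambda_x$ has non-negative weights. Choose a vector $\omega_1$ in a representation over $L_x$ whose line has scheme-theoretic stabiliser $P^+$. The orbit map $g\mapsto g\omega_1$ is a closed immersion of $U_x$ into an affine hyperplane not containing $0$. So every function on $U_x$ has the form $\langle\xi,g\omega\rangle$ with $\omega=\omega_1^{\otimes i}$ for some $i$. Let $W$ be the span of $U_x\omega$. It is a representation of $G$, as $U_xP^+$ is dense, and $\omega$ spans its weight space of largest weight. We must show that $\langle\xi,u_x\omega\rangle\neq0$ for $0\neq\xi\in W^*\otimes\breve F_x$.

 Suppose not. By \eqref{eq-u} we have $\langle\Psi\xi,h\omega\rangle=0$ in $B(R)$. Embed the strict henselisation $\Oc_Y^{sh}$ of $Y$ at $y$ into $E^s$, let $\tilde\eta$ be the resulting point of $\Ig$, and choose the parameters $t_i$ in $\Oc_{Y,y}$. The monomials $t^\alpha$ with exponents in $\ZZ[1/p]\cap[0,1)$ form a basis of $\Oc_Y^{sh,\perf}$ over $\Oc_Y^{sh}$, a basis of $\Omega$ over $E^s$, and a topological basis of $R$ over $R_0$. Write $h\omega=\sum t^\alpha m_\alpha$ with $m_\alpha\in W\otimes\Oc_Y^{sh}\rpot z$. Since $\Psi\xi$ has entries in $B(R_0)$, we get $\langle\Psi\xi,m_\alpha\rangle=0$ for every $\alpha$. As $B(R_0)$ is a domain, the $m_\alpha$ span a proper subspace $\Nc'$ over $E^s\rpot z$.

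 This $\Nc'$ is the smallest subspace over $E^s\rpot z$ whose base change contains $h\omega$. The line through $h\omega$ is the part of largest slope of $\Mc\otimes\Omega\rpot z$, so it is stable under $\Aut(\Omega/E)$. Hence $\Nc'$ is Galois stable and descends to $E\rpot z$. So the hull of $h\omega$ is a proper subspace. But by Proposition~\ref{prop-hull} it corresponds to a $U_x$-stable subspace containing $\omega$, which is a contradiction.
\end{proof}

\begin{thm}\label{thm-rigid}
 Assume \eqref{star}. Then $X=\tilde U$.
\end{thm}
\begin{proof}
 Fix $x$, and define $H\subset\tilde U_x$ by
 \[
  H(R')=\{c\in\tilde U_x(R')\mid uc\in X(R\hat\otimes R')\}.
 \]
 As $u$ is universal, $H$ consists of the points $c$ such that right multiplication by $c$ preserves $X$. So $H$ is closed under products. It is cut out by functions, namely the coefficients of the $f(uc)$, $f\in\mathfrak a$, with respect to the variables of $R$. Since $1\in X$, it suffices to show $H=\tilde U_x$ for every $x$.

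 We argue by descending induction and assume $\tilde U_{>j}\subset H$. For $N\in\tilde\uf_j$ let $[N]\in\tilde U_x$ be the point with $\xi_j=N$ and all other coordinates zero. The subfunctor $H_j=\{N\mid[N]\in H\}$ is closed under addition, and we have to show $H_j=\tilde\uf_j$.

 The $b_x\sigma_x$-equivariant morphisms $U_x\to\uf_i$ which are homogeneous of degree $i$ form a finite-dimensional $F_x$-vector space. Sending $\gamma$ to the morphism $g\mapsto\xi_i(g^{-1}\gamma g\gamma^{-1})$ is an algebraic map from $T_{F_x}$ to this space, and it vanishes at $\gamma=1$. Let $P_i^\theta$ be its derivative in the direction $\theta\in\Lie T(F_x)$. We claim that
 \begin{equation}\label{eq-claim}
  P_j^\theta(u_x)\in H_j(R)\qquad\text{for all }\theta .
 \end{equation}
 This will finish the proof. Indeed, by \eqref{star} there is a $\theta$ on which the differentials of all roots are non-zero. On $U_{\geq j}$ we have $P_j^\theta=\mathrm{ad}(\theta)\circ\xi_j$, so $P_j^\theta$ is surjective. By Proposition~\ref{prop-generic}, no non-zero linear form on $\uf_j$ kills $P_j^\theta(u_x)$. All $F_x$-multiples of this element lie in $H_j(R)$, because $P_j^\theta$ is linear in $\theta$. Hence $H_j=\tilde\uf_j$ by Lemma~\ref{lem-subgroup}.

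 To prove \eqref{eq-claim}, put $c=[P_j^\theta(u_x)]$. For large $l$ choose $\gamma_l\in T(F_x)$ with $\gamma_l=1+z^{jl}\theta+O(z^{2jl})$ in an analytic chart. Let $c_l\in\tilde U_x(R)$ be obtained from $u_x^{-1}\gamma_lu_x\gamma_l^{-1}$ by setting the coordinates of index $>j$ equal to zero. By Lemma~\ref{lem-torus} and the induction hypothesis, $uc_l\in X(R)$. By \eqref{eq-tau}, for $i\leq j$ we have
 \[
  \xi_i(\tau^{-l}c_l)=z^{(j-i)l}P_{i,l}(u_x),\qquad\text{where }P_{i,l}\to P_i^\theta\text{ for }l\to\infty.
 \]
 So for each $A$ the sequence $\tau^{-l}c_l$ converges $z$-adically to $c$ in $U_x((R/I_A)\rpot z)$. For large $l$ it follows that $(\tau^{-l}c_l)e=ce$ in $\Gr(R/I_A)$. We apply $\tau^l$ and multiply on the left by $u$. This gives, for $f\in\mathfrak a$,
 \begin{equation}\label{eq-cong}
  f(u\cdot\tau^lc)\equiv f(uc_l)=0\mod I_{AQ^l}\qquad\text{for all }l\text{ large in terms of }A.
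 \end{equation}

 Consider the series $g(t,t')=f(u(t)c(t'))\in R\hat\otimes R$ in two sets of variables. We must show that $g=0$. Otherwise choose $A$ such that $g$ has a term of degree less than $A$ in $t'$. Since $\Gr$ is ind-of finite type over $\FF_Q$, the point $ce\in\Gr(R/I_A)$ is defined over a finite $\FF_Q$-subalgebra $R_1\subset R/I_A$. Only finitely many monomials occur in the elements of $R_1$. As $u(t)$ acts on the point $c(t')e$, we deduce that
 \[
  g\equiv\sum_{\beta\in\Gamma}g_\beta(t)\,t'^\beta
 \]
 modulo terms of degree $\geq A$ in $t'$, where $\Gamma$ is a \emph{finite} non-empty set of exponents of degree less than $A$ and all $g_\beta$ are non-zero. If $l$ is sufficiently divisible, then $\tau^l\colon R_1\to R/I_{AQ^l}$ is the substitution $t\mapsto t^{Q^l}$. So \eqref{eq-cong} says that $\sum_\beta g_\beta(t)\,t^{Q^l\beta}\in I_{AQ^l}$. Order monomials by degree and then lexicographically. For large $l$ the least monomials of the summands are pairwise distinct, so the least of them survives in the sum. Its degree is at most $Q^l\max_\Gamma|\beta|+O(1)$, which is less than $AQ^l$. This contradiction proves \eqref{eq-claim}.
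\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-cont}]
 By Theorem~\ref{thm-rigid} the ideal $\mathfrak a$ maps to zero in $D$, and hence in $D_0$. So $Z$ and $\Cs$ agree near $y$, and the closure of $\eta$ is a connected component of $\Cs$. This proves the claim for $\Cs$. Now take a closed Hecke-stable subset of $\Ig$, and let $Z_K$ be its image in $\Ig/K$. The union of the irreducible components of $Z_K$ of dimension less than $d$ is Hecke-stable. Its image in $\Cs$ is closed and nowhere dense, and therefore empty. So each $Z_K$ is a union of connected components, and we pass to the limit over $K$.
\end{proof}

\section{Irreducibility of Igusa varieties}\label{sect-irred}

In this section $G$ is simply connected and absolutely almost simple, and $b$ is non-basic. We apply the previous results to $Z=\Cs$. We do not use Theorem~\ref{thm-rigid}, so \eqref{star} is not needed.

\begin{lem}\label{lem-cocompact}
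 Assume that $G$ is quasi-split over $F_v$. Let $H\subset G(F_v)$ be a closed cocompact subgroup which has a compact open subgroup $M$ that is Zariski dense in $G$. Then $H=G(F_v)$.
\end{lem}
\begin{proof}
 Recall that $G(F_v)$ is generated by the unipotent radicals of two opposite Borel subgroups, and that its proper normal subgroups are central.

 We first show that $M$ is Zariski dense in $\mathbf G=\Res_{F_v/F'}G$ for every closed subfield $F'\subset F_v$ of finite index. Let $\mathbf M$ be the identity component of the closure of $M$. It is normalised by $H$, since $H$ commensurates $M$. By Chevalley's theorem, the normaliser of $\mathbf M$ is the stabiliser of a point in a projective space over $F'$. The orbit of this point under $G(F_v)$ is compact. A split unipotent $F'$-group preserving a non-empty compact set of rational points of a projective space has a fixed point in this set: for $\GG_a$ take the limit of an orbit at infinity, and in general use induction. So $\mathbf M$ is normalised by $N(F_v)$, where $N$ is the unipotent radical of some Borel subgroup. Some $M$-conjugate of this Borel subgroup is opposite to it. Hence $\mathbf M(F')$ is an infinite normal subgroup of $G(F_v)$, and $\mathbf M=\mathbf G$.

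 By Pink's theorem \cite[Thm.~0.2]{Pink}, there are a closed subfield $F_1\subset F_v$ of finite index, a simply connected $F_1$-group $G_1$ and an isogeny $\varphi\colon G_{1,F_v}\to G_{F_v}$ such that the closure of $[M,M]$ is the image of an open subgroup of $G_1(F_1)$. Take $F'=F_1^p$. As $\mathbf G$ is perfect, $[M,M]$ is Zariski dense in it. So $\Res_{F_1/F'}G_1\to\mathbf G$ is surjective. Comparing dimensions, we see that $F_1=F_v$ and that the kernel is finite. If $\varphi$ were not central, its kernel would contain $\alpha_p$ over a separable extension, and the Weil restriction of $\alpha_p$ has dimension $p-1>0$. So $\varphi$ is central, hence an isomorphism. Thus $H$ is open and cocompact. It has finite index and therefore equals $G(F_v)$.
\end{proof}

\begin{prop}\label{prop-stab}
 If $G$ is quasi-split at $v\notin S$, then $G(F_v)$ acts trivially on $\pi_0(\Ig)$.
\end{prop}
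\begin{proof}
 Let $\tilde\eta$ be a geometric generic point of a component, and let $K^v$ be a small compact open subgroup of the part of $\JJ$ away from $v$. Let $H\subset G(F_v)$ be the stabiliser of the component of $\Ig/K^v$ containing $\tilde\eta$. By Corollary~\ref{cor-dense}, $H\cap\Gs(O_v)$ is Zariski dense. By Proposition~\ref{prop-periodic} the vectors $\omega_\Nc$ in \eqref{eq-deg} are fixed by $G(F_v)$. So Lemma~\ref{lem-qc} shows that $\tilde\eta\,G(F_v)$ lies over finitely many components of $\Cs$. Hence $H\backslash G(F_v)/\Gs(O_v)$ is finite. By Lemma~\ref{lem-cocompact} we have $H=G(F_v)$ for all $K^v$.
\end{proof}

\subsection{}\label{ss-lower}
We now suppose that $\Ig$ has two distinct connected components, with stabilisers $\mathsf H_1,\mathsf H_2\subset\JJ$, and derive a contradiction. Let $\Sigma\supset S$ be a finite set outside which $\Gs$ is reductive. By Proposition~\ref{prop-stab}, the closed subgroup $\mathsf H_i$ contains $G(\AA^\Sigma)$. It also contains $T_i(F)$, where $T_i$ is a maximal torus in the automorphism group of a $k$-point of the component. By Lemma~\ref{lem-torus} it contains an open subgroup of $\prod_{w\in\Sigma}T_i(F_w)$.

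Choose $K=\prod K_w$ with $K_w=\Gs(O_w)$ for $w\notin\Sigma$. For $w\in\Sigma$ we take $K_w$ so small that the following hold. The two components have distinct images in $\Ig/K$, these images contain dense open affine schemes $Y_1,Y_2$, and every coset $gT_i$ with $g\in K_w$ contains a regular semisimple element of $J_w$. The geometric monodromy group of the $K$-torsor over $Y_i$ is
\[
 \mathsf H_i\cap K=M_i\times\prod_{w\notin\Sigma}K_w,\qquad M_i\subset\prod_{w\in\Sigma}K_w.
\]
Integrating along the cosets of the torus, we see that almost every element of $M_i$ is regular semisimple in every $J_w$, $w\in\Sigma$.

We define a class function $f=\prod f_w\geq0$ on $K$. For $w\in\Sigma$ let $f_w$ be the characteristic function of an invariant compact open set of regular semisimple elements of $K_w$. We take these sets so large that the mean of $\prod_{w\in\Sigma}f_w$ over each $M_i$ exceeds $3/4$.

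Next fix a place $v\notin\Sigma$ at which $G$ splits. There we use a stabilising function in the sense of Labesse \cite{Labesse}. Let $T_v$ be an anisotropic maximal torus of $G_{F_v}$, and let $\iota$ run over representatives of the finitely many conjugacy classes of embeddings $T_v\to G_{F_v}$ stably conjugate to the inclusion. Let $V\subset T_v(F_v)$ be a non-empty compact open set of regular elements, no two of them stably conjugate, with $\iota(V)\subset K_v$ for all $\iota$. The characteristic function of the set of $K_v$-conjugates of $\iota(V)$ has constant non-zero orbital integrals on $\iota(V)$, and zero orbital integrals on $\iota'(V)$ for $\iota'\neq\iota$. So some positive combination $f_v$ of these functions has mean $1$ and has orbital integrals which are constant on stable classes. At the remaining places put $f_w=1$.

We may assume that $Y_1,Y_2$ are defined over $\FF_Q$. They have dimension $d$ by Proposition~\ref{prop-ST}. Let $\mathrm{Fr}_y$ denote the Frobenius class in $K$ of a point $y$. By the Lang--Weil form of Chebotarev's theorem, for all large and sufficiently divisible $m$ we have
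\begin{equation}\label{eq-lower}
 N_m:=\sum_{y\in(Y_1\sqcup Y_2)(\FF_{Q^m})}f(\mathrm{Fr}_y)\ \geq\ \tfrac32\,Q^{md}.
\end{equation}

\subsection{}
We bound $N_m$ by orbital integrals. Let $\mu_m=\prod\mu_{m,w}$ be the measure $f(a^{-m}g)\,dg$ on $\JJ$, where $\vol(K_w)=1$. Its mass is at most $1$. Let $\tilde y=(\bsf,h)$ lift a point $y\in Y_i(\FF_{Q^m})$. By \eqref{eq-frob} we have $\tilde y\,a^mg_y=\tilde y$ for a unique $g_y\in K$, and $g_y$ represents $\mathrm{Fr}_y$. This means that $ha^mg_yh^{-1}$ is an element $\gamma\in J_\bsf(F)$. The description of $\Ig(k)$ in the introduction gives
\[
 N_m\leq\sum_{(\bsf,\gamma)}\vol(T(F)\backslash T(\AA))\,O_\gamma(\mu_m),
\]
where we sum over isomorphism classes of pairs and $T$ is the centraliser of $\gamma$ in $J_\bsf$. If a pair contributes, then by the choice of $f_v$ the element $\gamma$ is regular semisimple in $G$, and $T$ is a maximal torus which is anisotropic at $v$.

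Let $G^*$ be the quasi-split inner form of $G$. As $\sigma(\gamma)=\bsf^{-1}\gamma\bsf$, the conjugacy class of $\gamma$ is defined over $F$. In a quasi-split group with simply connected derived group, over any field, a rational regular semisimple class has a rational point \cite[Thm.~A.1.1]{HK1}. So $\gamma$ determines the stable class of an element $\gamma_0\in G^*(F)$, whose centraliser is isomorphic to $T$.

Consider a second contributing pair with the same $\gamma_0$. By \cite[Cor.~A.1.2]{HK1} its automorphism is $G(\breve F)$-conjugate to $\gamma$. So the pair is isomorphic to $(t\bsf,\gamma)$ with $t\in T(\breve F)$. At each place $w$, the Newton cocharacter of a contributing pair is a rational cocharacter of $T$ determined by $\gamma$, because $\ord_w\chi(\gamma)=m\langle\chi,\lambda_w\rangle$ for every character $\chi$. Hence all localisations of the Newton point of $t$ vanish. By \cite[\S~3.7, Lem.~4.7]{HK1} the class of $t$ lies in $\Hone(F,T)$. At each place it moves $\gamma$ to the stable conjugate with invariant $t_w$.

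Since $T$ is anisotropic at $v$, the group $\Hone(F_v,T)$ surjects onto the Galois coinvariants of $X_*(T)$. By Tate--Nakayama duality the map $\Hone(F,T)\to\bigoplus_{w\neq v}\Hone(F_w,T)$ is thus surjective, and its kernel is finite. Let $c(T)$ be the order of this kernel times $\vol(T(F)\backslash T(\AA))$. Write $SO$ for the sum of the orbital integrals over a stable class. As the orbital integral at $v$ does not depend on $t_v$, summing over $t$ gives
\begin{equation}\label{eq-stable}
 N_m\leq\sum_{\gamma_0}c(T)\,O_\gamma(\mu_{m,v})\prod_{w\neq v}SO_\gamma(\mu_{m,w}),
\end{equation}
with one contributing pair $(\bsf,\gamma)$ chosen for each stable class $\gamma_0$ that occurs.

\subsection{}
We now construct a non-negative measure $\mu_m^*=f_m^*\,dg$ on $G^*(\AA)$ whose stable orbital integrals are at least those of $\mu_m$. Outside $\Sigma$ we identify $G$ with $G^*$, integrally at almost all places, and keep $\mu_{m,w}$.

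For $w\in\Sigma$, the group $J_w$ is an inner form of a Levi subgroup $M_w$ of $G^*_{F_w}$, the centraliser of a rational cocharacter conjugate to $\lambda_w$ \cite[\S~4.3]{Ko2}. We regard $a_w$ as a central element of $M_w(F_w)$. Both groups have simply connected derived group, and they have the same variety of regular semisimple conjugacy classes. Their regular semisimple loci are smooth over this variety. For $M_w$ the map is surjective on $F_w$-points, again by \cite[Thm.~A.1.1]{HK1}. So there is a non-negative measure $\mu'_w$ on $M_w(F_w)$, with locally constant density of compact support, which has the same push-forward as $\mu_{0,w}$. It has the same mass and is supported on compact elements. By Weyl's integration formula it has the same stable orbital integrals.

Choose a compact open subgroup $K_w^*\subset G^*(F_w)$ with an Iwahori decomposition for $M_w$, such that $\mu_w'$ is bi-invariant under $K_w'=K_w^*\cap M_w(F_w)$. Give both groups volume $1$, and write the density of $\mu'_w$ as $\sum c_i\mathbf 1_{K_w'g_iK_w'}$ with $c_i>0$. We put
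\[
 f^*_{m,w}=\sum c_i\mathbf 1_{K_w^*a_w^mg_iK_w^*}.
\]
For $\gamma\in M_w(F_w)$ regular in $G^*$ with centraliser $T$, the set $T(F_w)\backslash M_w(F_w)/K_w'$ injects into $T(F_w)\backslash G^*(F_w)/K_w^*$, with the same stabilisers. So the orbital integrals of $f^*_{m,w}$ are at least those of the translate $a_w^m\mu_w'$. Consequently $SO_{\gamma_0}(\mu^*_{m,w})\geq SO_\gamma(\mu_{m,w})$.

There is an $m_0$ such that the elements $a_w^mg_i$ are positive for the Iwahori decomposition when $m\geq m_0$. On positive elements the map $\mathbf 1_{K_w'gK_w'}\mapsto\mathbf 1_{K_w^*gK_w^*}$ respects convolution \cite[\S~6]{BK}, and it multiplies the mass by $|\det(g\mid\Lie U_w)|_w$. Hence $\mu_m^*$ has mass at most $Q^{md}$, and $f^*_{m,w}$ is the convolution of $f^*_{m_0,w}$ with the $(m-m_0)$-th power of $\mathbf 1_{K_w^*a_wK_w^*}$. Now consider
\[
 \mathcal I_m=\int_{G^*(F)\backslash G^*(\AA)}\ \sum_{\gamma\in G^*(F)}f_m^*(g^{-1}\gamma g)\,dg .
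\]
We have $\Hone(F,G^*)=1$ by \cite{Harder2}. So the conjugacy classes in the stable class of $\gamma_0$ are parametrised by $\Hone(F,T)$. Unfolding the integral therefore gives the sum \eqref{eq-stable} for $\mu_m^*$, taken over all stable classes. All terms are non-negative, so $N_m\leq\mathcal I_m$. The following lemma contradicts \eqref{eq-lower} and thus proves Theorem~\ref{thm-irred}.

\begin{lem}
 We have $\mathcal I_m\leq(1+o(1))\,Q^{md}$ for $m\to\infty$.
\end{lem}
\begin{proof}
 Complete the $K_w^*$ to a compact open subgroup $K^*$ under which all $f^*_m$ are bi-invariant. For $\mathsf x\in G^*(F)\backslash G^*(\AA)/K^*$ let $\epsilon_{\mathsf x}$ be its characteristic function, scaled to have $L^2$-norm $1$. Then $\mathcal I_m=\sum_{\mathsf x}\langle\mu_m^*\epsilon_{\mathsf x},\epsilon_{\mathsf x}\rangle$.

 We first show that the number of non-zero terms grows polynomially in $m$. Let $\varpi$ be the inverse of a uniformiser at one place. By reduction theory \cite{Harder1,Springer} there is a compact set $\Xi$ with $G^*(\AA)=\bigcup_\lambda G^*(F)\lambda(\varpi)\Xi$, where $\lambda$ runs over the dominant cocharacters of a maximal split torus. Suppose that $g\in\lambda(\varpi)\Xi$ and $f_m^*(g^{-1}\gamma g)\neq0$. For a simple root $\alpha$, take a representation generated by a vector $\omega$ whose line is stabilised exactly by the maximal parabolic subgroup of $\alpha$. Let $\chi$ be the weight of $\omega$. As $\gamma$ is regular elliptic at $v$, it does not stabilise this line. So $\langle\xi,\gamma\omega\rangle\in F^\times$ for a coordinate $\xi$ on a weight space of some weight $\chi'$, where $\chi-\chi'$ is a sum of simple roots in which $\alpha$ occurs. By the product formula
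 \[
  |\varpi|^{\langle\alpha,\lambda\rangle}\leq|\varpi|^{\langle\chi-\chi',\lambda\rangle}=\big|\langle\xi,\lambda(\varpi)^{-1}\gamma\lambda(\varpi)\omega\rangle\big|_\AA .
 \]
 The right hand side is at most exponential in $m$, since $\lambda(\varpi)^{-1}\gamma\lambda(\varpi)\in\Xi\cdot\mathrm{supp}(f_m^*)\cdot\Xi^{-1}$. So $\langle\alpha,\lambda\rangle=O(m)$ for all $\alpha$. Each $\lambda$ accounts for a bounded number of $\mathsf x$, which proves our assertion.

 Next choose $x\in S$ with $\lambda_x$ non-trivial. Let $\Pi$ be the averaging operator of $K_x^*a_xK_x^*$, so that $\Pi^j$ is that of $K_x^*a_x^jK_x^*$. By strong approximation \cite{Prasad1}, the quotient of $G^*(F)\backslash G^*(\AA)$ by the part of $K^*$ away from $x$ is $\Gamma\backslash G^*(F_x)$ for a lattice $\Gamma$. By \cite[Thm.~1]{BL}, the orthogonal complement $L_0^2$ of the constants in $L^2(\Gamma\backslash G^*(F_x))$ has no almost invariant vectors. The operator $(\Pi^j)^*\Pi^j$ averages over a compact open set containing $K_x^*$ and $a_x^{-j}K_x^*a_x^j$. For large $j$ these generate a non-compact open subgroup, because $K_x^*$ lies in only finitely many maximal compact subgroups. By a theorem of Tits \cite{Prasad2}, such a subgroup is all of $G^*(F_x)$. Hence $\Pi^j$ has norm less than $1$ on $L_0^2$.

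 It follows that $\mu_m^*$ has norm $O(Q^{md}\vartheta^m)$ on $L_0^2$ for some $\vartheta<1$. By the first step, $L_0^2$ contributes $o(Q^{md})$ to the sum of the non-zero terms. The constants contribute at most the mass of $\mu_m^*$, by Bessel's inequality.
\end{proof}

\section{Describing closures by invariants}\label{sect-closure}

\subsection{}\label{ss-twist}
Let $G$ be any reductive group satisfying \eqref{star}. Let $\bsf_0\in G(\breve F)$ be basic with trivial localisations outside $S$, and let $G_1$ be the simply connected cover of the derived group of the inner form $J_{\bsf_0}$. Extension of the structure group, followed by twisting with $\bsf_0$, turns $G_1$-isoshtukas into $G$-isoshtukas. Let $b_1$ be a family of local classes for $G_1$, trivial outside $S$, which is mapped to $b$. Choose isomorphisms realising this at all places, integral at almost all of them. By \S~\ref{ss-triples} we obtain a morphism
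\[
 \iota\colon\Ig_{G_1}^{b_1}\to\Ig_G^b,
\]
equivariant for a homomorphism $G_1(\AA^S)\to G(\AA^S)$.

\begin{lem}\label{lem-same}
 The Hecke orbits of any two points of $\iota(\Ig_{G_1}^{b_1}(k))$ have the same closure.
\end{lem}
\begin{proof}
 By Theorem~\ref{thm-cont}, the preimage of such a closure is a non-empty closed Hecke-stable union of connected components. We show that it is everything. The group $G_1$ is a product of Weil restrictions of absolutely almost simple groups $G_i$ over finite separable extensions $F_i/F$. By Shapiro's lemma, $\Ig_{G_1}^{b_1}$ is the product of Igusa varieties of the $G_i$. The non-basic factors are connected by Theorem~\ref{thm-irred}. In a basic factor every isoshtuka is basic at all places, hence basic, and hence trivial by \cite[Thm.~5.5 and its proof]{HK1}. Such a factor is $G_i(F_i)\backslash G_i(\AA_{F_i})$ with its usual topology. Its Hecke orbits are dense by weak approximation.
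\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 (1) Let $\bbf,\bbf'\in\B(F,G)$ localise to $b$ and have the same Kottwitz point. By \cite[Thm.~1.2]{HK1} there is a basic $\bsf_0$ with this Kottwitz point, and its localisations outside $S$ are trivial. By \cite[Cor.~5.7]{HK1}, $\bbf$ and $\bbf'$ come from classes in $\B(F,G_1)$. These have the same local Newton points. As $G_1$ is simply connected, they have the same localisations $b_1$. So both isogeny classes meet the image of $\iota$. Their closures are $\JJ$-stable, and thus they coincide by Lemma~\ref{lem-same}.

 If the Galois action on $\pi_1(G)$ is trivial, the Kottwitz point lies in $\pi_1(G)\otimes\mathrm{Div}(F)_0$, where $\mathrm{Div}(F)_0$ is the group of divisors whose coefficients sum to zero \cite[\S~2.6]{HK1}. This group embeds into $\bigoplus_w\pi_1(G)$, so the Kottwitz point is determined by $b$. Hence every isogeny class is dense in $\Ig^b$, and thus in every leaf of the Newton stratum.

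 (2) Put $G^{\rm ab}=G/G^\der$. As in (1), the Igusa variety of this split torus consists of a single isogeny class $G^{\rm ab}(F)\backslash G^{\rm ab}(\AA)$. Consider the fibre of $\Ig^b(k)$ over one of its points $(\delta,h^{\rm ab})$. By \cite[Thm.~1.2]{HK1} we can lift $\delta\in G^{\rm ab}(\breve F)$ to a basic $\bsf_0$. Every point of the fibre has a representative $(\bsf_1\bsf_0,h)$ with $\bsf_1\in G^\der(\breve F)$ and $h$ lifting $h^{\rm ab}$. Two such families $h$ differ by elements of $G^\der$. So the fibre lies in the image of a single morphism $\iota$.

 Now let $y,y'\in\Ig^b(k)$ and let $K\subset\JJ$ be a compact open subgroup. The image of $K$ in $G^{\rm ab}(\AA)$ is open. The map $G(\AA^S)\to G^{\rm ab}(\AA^S)$ is surjective because $G^\der$ is simply connected. By weak approximation for $G^{\rm ab}$, there are $g\in G(\AA^S)$ and $g'\in K$ such that $yg$ and $y'g'$ lie in the same fibre. By Lemma~\ref{lem-same}, the closure of the Hecke orbit of $y$ contains $y'g'$. As $K$ is arbitrary, it contains $y'$.
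\end{proof}

\appendix
\section{Two lemmas in characteristic $p$}

Let $E$ be a finitely generated extension of $\FF_Q$ with algebraic closure $\Omega$. We call a subset $\mathsf B\subset\Omega$ \emph{bounded} if there are $\beta_1,\dots,\beta_l\in\Omega$ such that $|\alpha|\leq\max_i|\beta_i|$ for all $\alpha\in\mathsf B$ and all non-archimedean absolute values on $\Omega$.

\begin{lem}\label{lem-functional}
 There is a non-zero $E$-linear map $\ell\colon\Omega\to E$ which takes bounded sets to finite sets.
\end{lem}
\begin{proof}
 Choose a polynomial ring $A=\FF_Q[t_1,\dots,t_N]$ such that $E$ is finite over its fraction field $E_0$. Let $A^+$ be the integral closure of $A$ in $\Omega$. Let $A_{\leq i}$ and $A^+_{\leq i}$ consist of the elements which have degree at most $i$ for every extension of the total degree to $\Omega$. Every bounded set lies in $f^{-1}A^+_{\leq i}$ for some non-zero $f\in A$ and some $i$.

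 The Rees ring $\bigoplus_{i\geq0}A_{\leq i}$ is a polynomial ring, and minimal polynomials show that $\bigoplus_{i\geq0}A^+_{\leq i}$ is integral over it. By Hochster's theorem \cite{Hochster}, a regular ring of characteristic $p$ is a direct summand of each of its finite extensions. So every finite graded subextension has a graded retraction. It has only finitely many, since the $A_{\leq i}$ are finite. By compactness there is a graded retraction of the whole extension. It yields an $E_0$-linear map $\ell_0\colon\Omega\to E_0$ with $\ell_0(1)=1$ and $\ell_0(A^+_{\leq i})\subset A_{\leq i}$. This map takes bounded sets to finite sets.

 Fix a non-zero $E_0$-linear form $\rho$ on $E$. There is a unique $E$-linear $\ell$ with $\rho\circ\ell=\ell_0$. The value $\ell(\alpha)$ is determined by the values $\ell_0(\epsilon\alpha)$, where $\epsilon$ runs over a basis of $E/E_0$. So $\ell$ has the required property.
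\end{proof}

For the second lemma we use the notation of \S~\ref{ss-coord}.

\begin{lem}\label{lem-subgroup}
 Let $N$ be an isocrystal over $\breve F_x$ with negative slopes, and let $H\subset\tilde N$ be a subfunctor which is cut out by functions and closed under addition. Assume that $F_x\cdot c\subset H(R)$ for a test ring $R$ and some $c\in\tilde N(R)$ which is not killed by any non-zero linear form on $N$. Then $H=\tilde N$.
\end{lem}
\begin{proof}
 Let $X_1,\dots,X_s$ be the additive coordinates on $\tilde N$ given by \eqref{eq-coord}. The additive functions $\sum_i\sum_{j\geq j_0}\alpha_{ij}X_i^{p^j}$ form a vector space of dimension $s$ over the skew field of Laurent series in the $p$-th power map.

 No non-zero additive function kills $F_x\cdot c$. Otherwise we could decompose it under the action of $\FF_{q_x}^\times$ and take a root, so that only powers of $q_x$ occur as exponents. By \eqref{eq-coord}, such a function is the coefficient of $z^0$ in $\langle\xi,\cdot\,\rangle$ for a linear form $\xi\neq0$ on $N$. Evaluating it on all $z^ic$ would give $\langle\xi,c\rangle=0$. By finiteness of the dimension, finitely many multiples of $c$ already have no common additive annihilator. We replace $c$ by their sum, written in disjoint sets of variables. Then $c\in H(R)$, and its coordinates $c_1,\dots,c_s$ are linearly independent over the skew field.

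 Give the variables of $R$ positive weights which are linearly independent over $\QQ$. Every non-zero element of the maximal ideal has a unique monomial of least weight. We write it as $t^{p^j\beta}$, with $\beta$ integral and not divisible by $p$, and call $\beta$ the type of the element. After an additive change of coordinates, the $c_i$ have distinct types. Indeed, suppose this holds for $c_1,\dots,c_{i-1}$. As long as $c_i$ has the same type as some $c_l$ with $l<i$, we cancel its least monomial by subtracting a term $\alpha c_l^{p^j}$. If this never stopped, the exponents $j$ would tend to infinity and we would obtain a linear relation. After rescaling and taking roots we may thus assume that $c_i=t^{\beta_i}+(\text{terms of higher weight})$, with distinct $\beta_i$ not divisible by $p$.

 The point $c(t^{(1)})+\dots+c(t^{(s)})$, in $s$ disjoint sets of variables, lies in $H$. The parts of least weight of its coordinates are $S_i=\sum_l(t^{(l)})^{\beta_i}$. The forms $d(t^{\beta_i})$ are linearly independent over $k$, so there are $s$ tangent vectors, at $s$ points, on which they give an invertible matrix. Hence the Jacobian matrix of $(S_i)$ has rank $s$, and the $S_i$ are algebraically independent. Let $g$ be a non-zero function on $\tilde N$, and let $g_0$ be its part of least weight, where $X_i$ has the weight of $t^{\beta_i}$. Then $g_0(S_1,\dots,S_s)\neq0$ is the part of least weight of the value of $g$ at our point. So no non-zero function vanishes on $H$.
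\end{proof}

\begin{thebibliography}{ARH21}

\bibitem[ARH14]{ARH1} E.~Arasteh Rad, U.~Hartl, \emph{Local $\mathbb P$-shtukas and their relation to global $\mathfrak G$-shtukas}, M\"unster J. Math. \textbf{7} (2014).

\bibitem[ARH21]{ARH2} E.~Arasteh Rad, U.~Hartl, \emph{Uniformizing the moduli stacks of global $\mathfrak G$-shtukas}, Int. Math. Res. Not. (2021), arXiv:1302.6351.

\bibitem[BL11]{BL} B.~Bekka, A.~Lubotzky, \emph{Lattices with and lattices without spectral gap}, Groups Geom. Dyn. \textbf{5} (2011).

\bibitem[BB19]{BB} G.~B\"ockle, F.~Breuer, \emph{The generic monodromy of Drinfeld modular varieties in special characteristic}, arXiv:1912.09820.

\bibitem[BK98]{BK} C.~Bushnell, P.~Kutzko, \emph{Smooth representations of reductive $p$-adic groups: structure theory via types}, Proc. London Math. Soc. \textbf{77} (1998).

\bibitem[CS17]{CS} A.~Caraiani, P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

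\bibitem[Cha95]{Chai1} C.-L.~Chai, \emph{Every ordinary symplectic isogeny class in positive characteristic is dense in the moduli}, Invent. Math. \textbf{121} (1995).

\bibitem[Cha08]{Chai2} C.-L.~Chai, \emph{A rigidity result for $p$-divisible formal groups}, Asian J. Math. \textbf{12} (2008).

\bibitem[CO11]{CO} C.-L.~Chai, F.~Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of Math. \textbf{173} (2011).

\bibitem[D'A23]{DAddezio} M.~D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023).

\bibitem[DvH22]{DvH} M.~D'Addezio, P.~van Hoften, \emph{Hecke orbits on Shimura varieties of Hodge type}, arXiv:2205.10344.

\bibitem[dJ98]{deJong} A.~J.~de Jong, \emph{Homomorphisms of Barsotti--Tate groups and crystals in positive characteristic}, Invent. Math. \textbf{134} (1998).

\bibitem[HK21]{HK1} P.~Hamacher, W.~Kim, \emph{On $\mathsf G$-isoshtukas over function fields}, Selecta Math. \textbf{27} (2021).

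\bibitem[HK22]{HK2} P.~Hamacher, W.~Kim, \emph{Point counting on Igusa varieties for function fields}, arXiv:2208.01069.

\bibitem[Har69]{Harder1} G.~Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. \textbf{7} (1969).

\bibitem[Har75]{Harder2} G.~Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. Reine Angew. Math. \textbf{274/275} (1975).

\bibitem[HV12]{HV} U.~Hartl, E.~Viehmann, \emph{Foliations in deformation spaces of local $G$-shtukas}, Adv. Math. \textbf{229} (2012).

\bibitem[Hoc73]{Hochster} M.~Hochster, \emph{Contracted ideals from integral extensions of regular rings}, Nagoya Math. J. \textbf{51} (1973).

\bibitem[vHX21]{vHX} P.~van Hoften, L.~X.~Xiao, \emph{Monodromy and irreducibility of Igusa varieties}, arXiv:2102.09870.

\bibitem[Kim19]{Kim} W.~Kim, \emph{On central leaves of Hodge-type Shimura varieties with parahoric level structure}, Math. Z. \textbf{291} (2019).

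\bibitem[Kot85]{Ko1} R.~Kottwitz, \emph{Isocrystals with additional structure}, Compositio Math. \textbf{56} (1985).

\bibitem[Kot97]{Ko2} R.~Kottwitz, \emph{Isocrystals with additional structure II}, Compositio Math. \textbf{109} (1997).

\bibitem[KS21]{KS} A.~Kret, S.~W.~Shin, \emph{$H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.

\bibitem[Lab99]{Labesse} J.-P.~Labesse, \emph{Cohomologie, stabilisation et changement de base}, Ast\'erisque \textbf{257} (1999).

\bibitem[Mar71]{Margulis} G.~A.~Margulis, \emph{On the action of unipotent groups in the space of lattices}, Mat. Sb. \textbf{86} (1971).

\bibitem[Neu16]{Neupert} S.~Neupert, \emph{Foliations and the cohomology of moduli spaces of bounded global $G$-shtukas}, arXiv:1610.05935.

\bibitem[Oor04]{Oort} F.~Oort, \emph{Foliations in moduli spaces of abelian varieties}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem[Pin98]{Pink} R.~Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra \textbf{206} (1998).

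\bibitem[Pra77]{Prasad1} G.~Prasad, \emph{Strong approximation for semi-simple groups over function fields}, Ann. of Math. \textbf{105} (1977).

\bibitem[Pra82]{Prasad2} G.~Prasad, \emph{Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits}, Bull. Soc. Math. France \textbf{110} (1982).

\bibitem[Spr94]{Springer} T.~A.~Springer, \emph{Reduction theory over global fields}, Proc. Indian Acad. Sci. Math. Sci. \textbf{104} (1994).

\bibitem[Sta10]{Stalder} N.~Stalder, \emph{The semisimplicity conjecture for $A$-motives}, Compos. Math. \textbf{146} (2010).

\end{thebibliography}

\end{document}
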